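\documentclass{article}
\usepackage{latexsym,amsmath,amssymb}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}
\newtheorem{Corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\hg}{\hat{\mathbf{g}}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\begin{document}

\title{On Static Many-Body Solutions of the Einstein-Euler Equations with Positive Cosmological Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that any $n\geq 2$ bodies, each a Schwarzschild black hole or a Tolman-Oppenheimer-Volkoff star of arbitrary compactness, can be placed in static equilibrium inside a cosmological horizon, for every sufficiently small $\Lambda>0$. The masses are arbitrary and there are no struts. In particular there are static vacuum solutions with any number of horizons, so that black hole uniqueness fails for $\Lambda>0$. For two equal black holes this confirms, in the range of small masses, a numerical discovery of Dias, Gibbons, Santos and Way. The construction is reduced to a kernel condition on each body, which is verified by dividing every harmonic of a perturbation by the radial derivative of the potential.
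\end{abstract}

\section{Introduction}

For a static spacetime $-N^2dt^2+g$ over a three-dimensional manifold $M$, the Einstein-Euler equations are
\begin{subequations}\label{EE}
\begin{align}
&N\Ric_g-\nabla^2N=\big(\Lambda+4\pi(\rho-p)\big)Ng,\\
&\triangle_g N=\big(4\pi(\rho+3p)-\Lambda\big)N,\\
&N\,dp+(\rho+p)\,dN=0. \label{Euler}
\end{align}
\end{subequations}
Each star may have its own equation of state, subject to\\

{\bf (A):} {\it $\rho$ and $p$ are functions of the enthalpy $u\in\R$. They vanish for $u\leq0$, are smooth and positive for $u>0$, and satisfy $dp/du=\rho+p$. Moreover $\rho\in C^{1,\alpha_0}_{\rm loc}(\R)$ for some $\alpha_0\in(0,1)$.}\\

This covers the polytropes $p=\mathsf{A}\rho^{1+1/\nu}$ with $\nu>1$. Equation \eqref{Euler} says that $u+\log N$ is constant in each star.

We take $\Lambda>0$ and look for solutions on a compact manifold with boundary such that
\begin{equation}\label{BC}
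N>0\ \mbox{ in the interior of } M,\qquad N=0,\ \ dN\neq0\ \mbox{ on }\partial M.
\end{equation}
The components of $\partial M$ are the horizons. On each of them $|\nabla N|$ is a constant, the surface gravity.

\

When $\Lambda=0$, static configurations are very rigid. G. Bunting and A. K. M. Masood-ul-Alam \cite{BM} excluded several black holes in vacuum, Masood-ul-Alam \cite{MuA} proved the spherical symmetry of static stellar models, and R. Beig and R. Schoen \cite{BS} excluded bodies separated by a totally geodesic surface.

When $\Lambda>0$, the classical simply connected vacuum solutions of \eqref{EE}, \eqref{BC} are those of de Sitter, Schwarzschild-de Sitter and Nariai. They have at most two horizons. Whether there are others is the uniqueness problem for static black holes with $\Lambda>0$, which goes back to W. Boucher, G. Gibbons and G. Horowitz \cite{BGH}. O. Kobayashi \cite{Ko} and J. Lafontaine \cite{La} classified the conformally flat solutions. L. Ambrozio \cite{Am} restricted the topology of a general solution, without bounding the number of horizons. S. Borghini, P. Chru\'sciel and L. Mazzieri \cite{BCM} proved the uniqueness of Schwarzschild-de Sitter under a hypothesis on the set where $N$ is maximal. P. Hintz \cite{Hi} glued many black holes into de Sitter space, but they recede from one another.

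In 2023 \'O. Dias, G. Gibbons, J. Santos and B. Way \cite{DGSW} found numerically a static pair of equal black holes whose attraction is balanced by the cosmological repulsion. They also explained the balance by a Newtonian computation. This is the work closest to ours. To our knowledge no existence proof has been given, either for black holes or for stars.

The purpose of this article is to give one, for any number of bodies of either kind and of any masses. The bodies are not assumed to be weakly gravitating or dynamically stable.

The starting point is the treatment of rotating Newtonian stars by J. Jang and T. Makino \cite{JM}, from which we take two ideas. First, the matter is written as a function of an enthalpy whose central value is prescribed. The free boundary then disappears, and radial perturbations obey an initial value problem. Second, existence is reduced to a kernel condition, named {\bf (HL)} in \cite{JM} after U. Heilig \cite{He} and L. Lichtenstein \cite{Li}. It is checked by dividing each harmonic of a perturbation by the radial derivative of the equilibrium potential. We find that this division works for relativistic stars and for black holes in one argument. For a black hole the surface gravity plays the role of the central enthalpy.

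Several other ingredients are borrowed. The absence of static multipole perturbations has been shown in various settings, see \cite{RW} for black holes and \cite{LMI,MRV} for stars. We use the divergence gauge of \cite{BE}, weighted estimates as in other gluing problems for Einstein metrics \cite{Bi}, and surface integrals for the forces in the manner of A. Einstein, L. Infeld and B. Hoffmann \cite{EIH}. A Newtonian gluing construction near central configurations is given in \cite{CDD}.

Section 2 sets up the problem and builds an approximate solution. Section 3 states the results and verifies the kernel condition. In Section 4 we solve the equations up to a gauge term and finitely many external forces. In Section 5 we remove these by moving the bodies. Section 6 comments on the scope of the results, and the Appendix contains two facts about flat space and the sphere.

\section{Notations and problem setting}

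We fix $\alpha\in(0,\alpha_0)$. With $(g,N)$ we associate the Riemannian metric
$$\bg=N^2d\tau^2+g,\qquad U=\log N,$$
on $M\times\R$. A tensor is called {\it static} if it is invariant under the translations and the reflection of $\tau$. All tensors below are static. We write
$$\K V=\tfrac12\mathcal{L}_V\bg,\qquad (h,k)=\int_M\langle h,k\rangle N\,dv_g .$$

Near each horizon our reference metrics will be exactly Schwarzschild or de Sitter, with some surface gravity $\kappa$. If $\tau$ is taken modulo $2\pi/\kappa$ and the circles over the horizon are collapsed, a collar of the horizon becomes a smooth Riemannian manifold $D^2\times S^2$. {\it Regularity at a horizon always means regularity on this manifold.} The period depends on the horizon, which is harmless because nothing depends on $\tau$. In particular, integration by parts produces no terms at the horizons.

The system \eqref{EE} is equivalent to $\E(\bg)=0$, where
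\begin{equation}
\E(\bg)=\Ric-\tfrac12\operatorname{Scal}\bg+\Lambda\bg-8\pi T,\qquad T=p\,g-\rho N^2d\tau^2 .
\end{equation}
As in \cite{JM}, for a star with center $O$ and central enthalpy $u_{O}$ we put
\begin{equation}\label{enth}
u=u_{O}+U(O)-U
\end{equation}
in a fixed ball about $O$, near whose boundary $u<0$. Outside these balls $T=0$. Then \eqref{Euler} holds identically, and therefore
\begin{equation}\label{Bianchi}
\dv_{\bg}\E(\bg)=0
\end{equation}
in the sense of distributions for every $C^2$ metric $\bg$ under consideration.\\

A {\it body} of mass $m>0$ is one of the following spherically symmetric solutions with $\Lambda=0$, written in isotropic coordinates as $e^{2U}d\tau^2+e^{2\omega}|dy|^2$:

\textbullet\ a black hole, that is, on $|y|\geq m/2$,
\begin{equation}\label{Schw}
e^{U}=\frac{2|y|-m}{2|y|+m},\qquad e^{\omega}=\Big(1+\frac{m}{2|y|}\Big)^2 ;
\end{equation}

\textbullet\ a star, that is, a Tolman-Oppenheimer-Volkoff solution on $\R^3$ with regular center and finite radius, which obeys {\bf (A)} and equals \eqref{Schw} outside the fluid.

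In both cases $U$ is strictly increasing in $|y|$. For polytropes with $1<\nu<3$, every central enthalpy gives a star \cite{Ma}.

On a body, let $\mathcal{D}$ be the completion of the vector fields of bounded support in the norm $\|\nabla V\|_{L^2}+\|V/(1+|y|)\|_{L^2}$. For $z\in\R^3$, let $X_z$ be the constant field $z$ times a fixed smooth radial function which is $0$ near the center or the horizon and $1$ near infinity. Note that $\K X_z=O(|y|^{-2})$ is in $L^2$.

\begin{Lemma}\label{Lem.1}
On any body the following hold.

(i) $\|V\|_{\mathcal{D}}\leq C\|\K V\|_{L^2}$ for $V\in\mathcal{D}$.

(ii) There is a unique $Y_z\in\mathcal{D}$ such that $\mathsf{t}_z=\K(X_z+Y_z)$ is divergence free. The map $z\mapsto\mathsf{t}_z$ is linear, injective and $O(3)$-equivariant, and $\mathsf{t}_z\in C^{1,\alpha}_{\rm loc}$.

(iii) If $V\in C^2$, $\dv\K V$ has bounded support and $V=O(|y|^{2/3})$, then $V$ has a limit $z$ at infinity and $V-X_z\in\mathcal{D}$.
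\end{Lemma}

Proof. A static Killing field preserves $N$, so it is tangent to the spheres and is a rotation. Hence $X_z+Y$ with $Y\in\mathcal{D}$ is Killing only if $z=0$ and $Y=0$.

We have
$$2\|\K V\|_{L^2}^2=\|\nabla V\|_{L^2}^2+\|\dv V\|_{L^2}^2-(\Ric V,V),$$
and $\Ric$ has bounded support. With Hardy's inequality this bounds $\|V\|_{\mathcal{D}}$ by $\|\K V\|_{L^2}$ plus the $L^2$ norm of $V$ on a fixed bounded set. The latter term is removed by Rellich's theorem, since $\mathcal{D}$ contains no Killing field. This proves (i).

By (i), $\K\mathcal{D}$ is closed in $L^2$, and $\mathsf{t}_z$ is the projection of $\K X_z$ on its orthogonal complement. Injectivity follows from the first paragraph, and regularity from the ellipticity of $\dv\K$. Finally (iii) follows from Proposition \ref{Prop.A}(ii) of the Appendix. $\square$\\

We choose a smooth radial cutoff $\zeta\geq0$ of bounded support, so large that
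\begin{equation}\label{S}
S(z):=\zeta\,\mathsf{t}_z\quad\mbox{satisfies}\quad (S(z),\mathsf{t}_z)>0\quad\mbox{for } z\neq0 .
\end{equation}
The tensor $S(z)$ will act as an external force on the body.

\begin{Lemma}\label{Lem.2}
On a body, let $V\in C^2$ tend to $0$ at infinity, let $c\in\R^3$, and put $\sigma=\K V+S(c)$. If $\dv\sigma=0$ and $(\sigma,\K X_z)=0$ for all $z$, then $c=0$ and $V=0$.
\end{Lemma}

Proof. By Lemma \ref{Lem.1}(iii), $V\in\mathcal{D}$. Both $\sigma$ and $\mathsf{t}_c$ are orthogonal to $\K\mathcal{D}$, so
$$0=(\sigma,\K X_c)=(\sigma,\mathsf{t}_c)=(S(c),\mathsf{t}_c).$$
Thus $c=0$. Then $\|\K V\|^2_{L^2}=(\sigma,\K V)=0$, and $V=0$. $\square$\\

Now let $n\geq2$ bodies $\bg_1,\dots,\bg_n$ with masses $m_1,\dots,m_n$ be given. Their positions will be governed by
\begin{equation}
W(q)=\frac12\sum_im_i|q_i|^2+\sum_{i<k}\frac{m_im_k}{|q_i-q_k|},\qquad q\in(\R^3)^n,
\end{equation}
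whose critical points are the central configurations of celestial mechanics. Let $\Gamma$ be a compact subgroup of $O(3)$ which also acts on the labels $1,\dots,n$, permuting only identical bodies. Put
$$E=\{q\in(\R^3)^n\ |\ \gamma q_i=q_{\gamma(i)}\ \ \forall\gamma\in\Gamma,\ \forall i\}.$$
Then $\nabla W(q)\in E$ for $q\in E$. Let $\bar q\in E$ consist of distinct points, and let $q$ range over a small closed ball $Q\subset E$ about $\bar q$. All constants will be uniform in $q\in Q$.

Write $\Lambda=3\epsilon^6$ and $\mu=\epsilon^3$, and shrink all lengths by the factor $\mu$. The cosmological constant becomes $3$, and the density and pressure are multiplied by $\mu^{-2}$. We place the $i$-th body at $x_i=\epsilon q_i$ and use near it the coordinates $y_i=(x-x_i)/\mu$ and $\tau/\mu$. Tensors are transferred between the two scales by keeping their Cartesian components. The manifold is
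$$M=\{|x|\leq2\}\setminus\bigcup_{\rm black\ holes}\{|y_i|<m_i/2\}.$$
The de Sitter metric $\bg_0$, which is the unit sphere $S^4$, has
$$e^{U_0}=\frac{4-|x|^2}{4+|x|^2},\qquad e^{\omega_0}=\frac{4}{4+|x|^2}.$$

Put $\bw_0=(U_0,\omega_0)$ and $\bw_i=(U_i,\omega_i)(y_i)$. Fix $r_\infty$ so that each star or horizon, and the support of the tensors $S_i$ given by \eqref{S}, lie in $|y_i|<r_\infty$. This is the ball used in \eqref{enth}. Let $\zeta_i$ be a radial cutoff equal to $1$ for $|y_i|\leq r_\infty$ and to $0$ for $|y_i|\geq2r_\infty$. Let $\zeta_0$ be a radial cutoff equal to $1$ for $|x|\leq1/2$ and to $0$ for $|x|\geq1$. The approximate solution $\hg=e^{2\hat U}d\tau^2+e^{2\hat\omega}|dx|^2$ is defined by
\begin{equation}
(\hat U,\hat\omega)=\sum_{i\geq1}\zeta_i\bw_i+\Big(1-\sum_{i\geq1}\zeta_i\Big)\Big(\bw_0+\zeta_0\sum_{k\geq1}\bw_k\Big).
\end{equation}

We use the weight $\dd(x)=\mu+\min_i|x-x_i|$. Each point has a chart of size comparable to $\dd$ in which $\dd^{-2}\hg$ is uniformly positive and uniformly bounded in $C^{2,\alpha}$. We put
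$$\|v\|_{k,b}=\sum_{j\leq k}\sup\dd^{\,b+j}|\nabla^jv|+\sup\dd^{\,b+k+\alpha}[\nabla^kv]_{\alpha},$$
where the H\"older seminorms are taken in these charts.

\begin{Lemma}\label{Lem.3}
$\|\E(\hg)\|_{0,7/3}\leq C\epsilon^3$.
\end{Lemma}

Proof. For a metric $e^{2U}d\tau^2+e^{2\omega}|dx|^2$ in vacuum, with $\Lambda=3$ and flat derivatives,
\begin{align}
\E_{jk}={}&(\delta_{jk}\triangle-\partial_j\partial_k)(U+\omega)+\partial_j\omega\,\partial_k\omega-\partial_jU\partial_kU \nonumber\\
&+\partial_j\omega\,\partial_kU+\partial_k\omega\,\partial_jU+\big(|\nabla U|^2+3e^{2\omega}\big)\delta_{jk},\label{Ejk}\\
e^{2\omega-2U}\E_{\tau\tau}={}&2\triangle\omega+|\nabla\omega|^2+3e^{2\omega}.\nonumber
\end{align}

In $|y_i|\leq2r_\infty$ the metric differs from $\bg_i$ by $O(\epsilon^2)$ in $C^{2,\alpha}$ with respect to $y_i$. So $\dd^{7/3}|\E(\hg)|\leq C\mu^{1/3}\epsilon^2=C\epsilon^3$ there.

In the rest of $|x|\leq1/2$ we have $(\hat U,\hat\omega)=\sum_{k\geq0}\bw_k$, and every summand is an exact solution with its own cosmological constant. By \eqref{Ejk}, only the products $\partial\bw_i\,\partial\bw_k$ with $i\neq k$ and the term $3(e^{2\hat\omega}-e^{2\omega_0})$ remain. Since $|\partial\bw_0|\leq C(\epsilon+\dd)$ and $|\partial\bw_k|\leq C\mu|x-x_k|^{-2}$, we get
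$$|\E(\hg)|\leq C\mu(\epsilon+\dd)\dd^{-2}.$$

In $|x|\geq1/2$ the error is $O(\mu)$. The H\"older seminorms are estimated in the same way. $\square$

\section{Results}

\begin{Definition}
The configuration $\bar q\in E$ is said to be admissible if

{\bf (a1):} no nonzero skew-symmetric matrix commutes with all of $\Gamma$;

{\bf (a2):} $\bar q$ is a nondegenerate critical point of the restriction of $W$ to $E$.
\end{Definition}

On a body, $\E'$ denotes the linearization of $\E$ with $\Lambda=0$, the central enthalpy being fixed through \eqref{enth}. The kernel condition of \cite{JM} must now allow for translations.

\begin{Definition}
A body satisfies the condition {\bf (HL)} if every symmetric $2$-tensor $h\in C^2$ with
\begin{equation}\label{HL}
\E'h=0,\qquad \dv h=0,\qquad |\nabla^jh|\leq C(1+|y|)^{-1/3-j}\quad(j\leq2)
\end{equation}
equals $\mathsf{t}_z$ for some $z\in\R^3$.
\end{Definition}

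The first theorem is stated in the original units.

\begin{Theorem}\label{Th.1}
Suppose that the $n$ bodies satisfy {\bf (HL)} and that $\bar q$ is admissible. Then for every sufficiently small $\Lambda=3\epsilon^6>0$ there are $q=\bar q+O(\epsilon^{2/3})$ in $E$ and a $\Gamma$-invariant solution of \eqref{EE}, \eqref{BC} on
$$\{|x|\leq2\epsilon^{-3}\}\setminus\bigcup_{\rm black\ holes}\{|x-\epsilon^{-2}q_i|<m_i/2\}$$
with the following properties.

(i) It is of class $C^{2,\alpha}$, and outside the stars it is smooth up to the boundary. The surface gravity is $\epsilon^3$ on the outer horizon and $1/(4m_i)$ on the horizon of the $i$-th body, if this is a black hole.

(ii) If the $i$-th body is a star, it has the prescribed equation of state, and its enthalpy at $\epsilon^{-2}q_i$ has the prescribed central value.

(iii) On any ball of fixed radius about $\epsilon^{-2}q_i$, the metric $\bg$ differs from $\bg_i$ by $O(\epsilon^2)$ in $C^2$.
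\end{Theorem}

The proof occupies Sections 4 and 5. The hypothesis on the bodies is never a restriction:

\begin{Theorem}\label{Th.2}
Every body satisfies {\bf (HL)}.
\end{Theorem}

Proof. In terms of $\tilde g=N^2g$ the equations with $\Lambda=0$ read
\begin{equation}\label{conf}
\Ric_{\tilde g}=2\,dU\otimes dU-B\tilde g,\qquad \triangle_{\tilde g}U=A,
\end{equation}
where $A=4\pi e^{-2U}(\rho+3p)$ and $B=16\pi e^{-2U}p$ are functions of $U$ with $dB/dU=-4A$. Write $\tilde g=ds^2+R(s)^2g_{S^2}$, where $s=0$ at the center or the horizon, and put
$$\psi=\frac{dU}{ds}.$$
With primes for $d/ds$, \eqref{conf} gives
\begin{equation}\label{back}
(R^2\psi)'=R^2A,\qquad \frac{R''}{R}=\frac B2-\psi^2,\qquad \frac{R'^2-1}{R^2}=\frac B2+\psi^2 .
\end{equation}
We have $\psi>0$. In vacuum $R^2\psi=m$, at the center of a star $\psi$ is comparable to $s$, and $R/s\to1$ at infinity. Differentiating the first equation of \eqref{back} and using the other two, we find
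\begin{equation}\label{psi}
(R^2\psi')'=(2+R^2\mathcal{V})\psi,\qquad \mathcal{V}:=4\psi^2+\frac{dA}{dU}.
\end{equation}

Let $h$ satisfy \eqref{HL}. Averaging over $O(3)$ against matrix coefficients preserves \eqref{HL}. So we first assume that $h$ has a definite parity and is built from one spherical harmonic $Y$ of degree $\ell$. We claim that
\begin{equation}\label{gauge}
h=\mathcal{L}_V\bg\quad\mbox{on }\{s>0\},\qquad V\in C^1,\quad V=O(s^{2/3})\ \mbox{ as } s\to\infty.
\end{equation}
Dots will denote variations. Subtracting a Lie derivative preserves the linearized equations on $\{s>0\}$, which we read in the sense of distributions. For $\ell\geq1$ we have $\dot U(O)=0$ in a star, so these equations are the linearization of \eqref{conf} with fixed functions $A$ and $B$.

Let $D$ be the derivative on the unit sphere and $\mathring D^2$ the trace-free Hessian. A perturbation of even parity has the form $\dot U=\eta Y$ and
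$$\dot{\tilde g}=2aY ds^2+\beta(ds\otimes dY+dY\otimes ds)+2R^2\big(bYg_{S^2}+e\mathring D^2Y\big).$$
For the Lie derivative along $V=vY\partial_s+fDY$ the coefficients are
\begin{equation}\label{Lie}
(\eta,a,\beta,b,e)=\Big(\psi v,\ v',\ v+R^2f',\ \frac{R'}{R}v-\frac{\ell(\ell+1)}{2}f,\ f\Big).
\end{equation}

Case $\ell\geq2$, even. Subtract \eqref{Lie} with $f=e$ and $v=\beta-R^2e'$. Then $V=O(s^{2/3})$, and the new coefficients have $\beta=e=0$. The spheres are now umbilic, so the trace-free angular part of the Ricci equation reduces to $a\mathring D^2Y=0$. Hence $a=0$. The Codazzi equation and the equation for $U$ give
\begin{equation}\label{Cod}
b'=-2\psi\eta,\qquad \frac{(R^2\eta')'}{R^2}-\frac{\ell(\ell+1)}{R^2}\eta+2\psi b'=\frac{dA}{dU}\eta .
\end{equation}
Thus $\eta$ solves \eqref{psi} with $2$ replaced by $\ell(\ell+1)$. Following \cite{JM}, we divide by $\psi$. The quotient $H=\eta/\psi$ satisfies
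\begin{equation}\label{H}
(R^2\psi^2H')'=\big(\ell(\ell+1)-2\big)\psi^2H .
\end{equation}

In terms of the original coefficients,
$$H=\frac{\eta}{\psi}-\beta+R^2e' .$$
Since $h$ and $\nabla h$ are bounded, $|\eta|\leq C$, $|\beta|\leq CR$ and $|e'|\leq C/N$. As $s\to0$, both $R$ and $R^2/N$ tend to $0$. So does $\eta/\psi$: at a horizon $\psi\to\infty$, and at a center $\eta=O(s^2)$ because $\dot U\in C^2$ and $\ell\geq2$. Therefore $H(+0)=0$. At infinity the bounds in \eqref{HL} give $H=O(s^{5/3})$.

If $H\not\equiv0$, then after a change of sign $H>0$ and $H'>0$ at some point. By \eqref{H}, $R^2\psi^2H'$ increases from there on. Since $R^2\psi^2=m^2/R^2$ for large $s$, the function $H$ grows at least like $s^3$, a contradiction. Hence $\eta=0$ in the new gauge. Then $b$ is constant by \eqref{Cod}, and it tends to $0$ at infinity. This proves \eqref{gauge}.

Case $\ell=1$, even. Here $e$ is absent. Subtract \eqref{Lie} with $v'=a$, $R^2f'=\beta-v$ and $f(\infty)=0$. Then $V=O(s^{2/3})$, the new coefficients have $a=\beta=0$, and \eqref{Cod} holds. The Gauss equation gives
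$$\frac{R'}{R}b'=\psi\eta'-A\eta .$$
With \eqref{Cod} and \eqref{back} this says $\psi\eta'=\psi'\eta$. So $\eta/\psi$ is constant, and we make it zero by adding a constant to $v$ and adjusting $f$. As before $b=0$.

Case $\ell\geq1$, odd. Now $\dot U=0$, and only $\beta$ and $e$ occur, with $DY$ and $\mathring D^2Y$ composed with the rotation $J$ by a right angle. The field $V=fJDY$ with $R^2f'=\beta$ and $f(\infty)=0$ removes $\beta$. For $\ell=1$ nothing remains. For $\ell\geq2$ the Codazzi equation gives $e'=0$, and $e=0$ by decay.

Case $\ell=0$. Let $r$ be the area radius, so that $g=(1-2\mathsf{m}/r)^{-1}dr^2+r^2g_{S^2}$. A radial field $V=O(r^{2/3})$ removes the angular part of $h$. What remains is a solution $(\dot{\mathsf{m}},\dot U)$ of the linearization of
$$\frac{d\mathsf{m}}{dr}=4\pi r^2\rho,\qquad \frac{dU}{dr}=\frac{\mathsf{m}+4\pi r^3p}{r(r-2\mathsf{m})},$$
with $\dot U\to0$ at infinity.

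For a star, $\dot{\mathsf{m}}(0)=0$, and $\dot u=\dot U(0)-\dot U$ vanishes at $r=0$. On bounded intervals we obtain
$$|\dot{\mathsf{m}}(r)|\leq Cr^3\sup_{[0,r]}|\dot u|,\qquad \Big|\frac{d\dot u}{dr}\Big|\leq Cr\sup_{[0,r]}|\dot u| .$$
Hence $\dot u=\dot{\mathsf{m}}=0$, and $\dot U=0$ by decay.

For a black hole, what remains is a variation $\dot m$ of the mass. The scalar $|\nabla N|^2(1-N^2)^{-4}$ equals $1/(16m^2)$ on Schwarzschild. So its variation is gauge invariant and equals $-\dot m/(8m^3)$. Computed from the original $h$, this variation is
$$\frac{h(\mathbf{e}_\tau,\mathbf{e}_\tau)-h(\mathbf{e}_r,\mathbf{e}_r)}{16m^2}+O(N)$$
near the horizon, where $\mathbf{e}_\tau,\mathbf{e}_r$ are unit vectors. It tends to $0$, since $h$ is continuous and invariant under the rotations of $D^2$. Hence $\dot m=0$. The claim \eqref{gauge} is now proved in all cases.

The equation $h=\mathcal{L}_V\bg$ expresses $\nabla^2V$ linearly through $\nabla h$ and the curvature applied to $V$. Integration along radial geodesics shows that $V$, $\nabla V$ and $\nabla^2V$ stay bounded as $s\to0$. The set $\{s=0\}$ has codimension at least two, so $V$ extends across it, and $\dv\K V=0$ everywhere. By elliptic regularity and Lemma \ref{Lem.1}, $h=\mathsf{t}_z$ for some $z$.

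Finally, $\mathsf{t}_z$ is even of degree $1$. So all other components of a general solution of \eqref{HL} vanish, and the solution itself is some $\mathsf{t}_z$. $\square$\\

The two theorems together give

\begin{Corollary}\label{Cor.1}
The conclusion of Theorem \ref{Th.1} holds for arbitrary bodies and every admissible configuration.
\end{Corollary}

{\bf Applications:}\\

\textbullet\ Take any $n\geq2$ bodies, in any order along a line. Let $\Gamma=O(2)$ be the group fixing the line pointwise, so that {\bf (a1)} holds. On the convex set $q_1<\dots<q_n$ the function $W$ has positive definite Hessian, and it tends to $+\infty$ at the boundary and at infinity. Its minimum point, which is Moulton's configuration \cite{Mo}, is admissible. Hence {\it any $n$ black holes and stars can be put in static equilibrium for all small $\Lambda>0$}. For $n=2$ the coordinate distance between the bodies is
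$$\Big(\frac{3(m_1+m_2)}{\Lambda}\Big)^{1/3}\big(1+O(\Lambda^{1/9})\big).$$
For equal masses the leading term is the Newtonian value of \cite{DGSW}.\\

\textbullet\ If all the bodies are black holes, we obtain a smooth vacuum solution of \eqref{EE}, \eqref{BC} on $S^3$ minus $n+1$ balls. It is simply connected and has $n+1\geq3$ horizons. Thus {\it the de Sitter, Schwarzschild-de Sitter and Nariai solutions are not the only ones, and there is no bound on the number of horizons}.\\

\textbullet\ The bodies need not lie on a line. Put identical bodies at the vertices of a regular polygon with $n\geq3$, or of a Platonic solid, and let $\Gamma$ be the full symmetry group in $O(3)$. Then {\bf (a1)} holds and $E$ is a line. On a half of this line $W=C_1t^2+C_2/t$ with $C_1,C_2>0$, and the minimum point is admissible.

\section{Solution up to external forces}

We return to the units with $\Lambda=3$ and assume the hypotheses of Theorem \ref{Th.1}. For $c\in E$ put
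$$\mathcal{S}(c)=\mu^{-7/3}\sum_iS_i(c_i)(y_i),$$
so that $\|\mathcal{S}(c)\|_{1,7/3}\leq C|c|$. Let $\mathfrak{E}$ be the space of $\Gamma$-invariant symmetric $2$-tensors with $\|h\|_{2,1/3}<\infty$ and
\begin{equation}\label{orth}
(h,S_i(z))=0\qquad\mbox{for all } i \mbox{ and } z,
\end{equation}
the pairing being that of $\hg$. Let $\mathfrak{F}$ be the space of $\Gamma$-invariant symmetric $2$-tensors with the norm $\|\cdot\|_{0,7/3}$. We shall solve
\begin{equation}\label{mod}
\E(\bg)=\K_{\bg}\xi+\mathcal{S}(c),\qquad \bg=\hg+h,\quad \xi=\dv_{\hg}h,
\end{equation}
for $(h,c)\in\mathfrak{E}\times E$. Here $\xi$ is made a vector field by means of $\hg$. The linear part in $h$ is
$$Lh=\E'(\hg)h-\K_{\hg}\dv_{\hg}h .$$

The operator $L$ is elliptic, with symmetric principal symbol. Indeed, take a unit covector $\theta$, and let $\Pi$ be the metric on $\theta^\perp$. The symbol of $\E'$ annihilates the symmetric products of $\theta$ with covectors. On their orthogonal complement, which consists of the tensors on $\theta^\perp$, it is $h\mapsto\frac12(h-(\tr h)\Pi)$, with eigenvalues $1/2$ and $-1$. The symbol of $\K\dv$ is invertible on the first space and vanishes on the second.

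The next lemma will be used twice. We consider a sequence $\epsilon\to0$ with $q\in Q$, and omit the index. Let $P$ be either $L$, or the operator $\dv\K$ of a metric $\hg+h$ with $\|h\|_{2,1/3}\leq C\epsilon^3$. Let $v$ be a sequence with $\|v\|_{2,1/3}\leq1$. Along a subsequence, $v$ converges in $C^2_{\rm loc}$ to some $v^{(0)}$ on $S^4\setminus\{x=0\}$. Likewise $\mu^{1/3}v$, as a function of $y_i$, converges in $C^2_{\rm loc}$ to some $v^{(i)}$ on the $i$-th body, and
$$|\nabla^jv^{(i)}|\leq C(1+|y|)^{-1/3-j}\qquad(j\leq2).$$

\begin{Lemma}\label{Lem.4}
(i) If $Pv\to0$ locally uniformly away from $x=0$, then $v^{(0)}$ extends to a smooth solution of the limiting equation on all of $S^4$.

(ii) If $\|Pv\|_{0,7/3}\to0$ and $v^{(0)},\dots,v^{(n)}$ all vanish, then $\|v\|_{2,1/3}\to0$.
\end{Lemma}

Proof. (i) The circle $\{x=0\}$ has codimension three, and $|v^{(0)}|\leq C|x|^{-1/3}$. Cutting off a test function at distance $t$ from the circle causes an error $O(t^{2/3})$. So $v^{(0)}$ is a weak solution on $S^4$, and it is smooth.

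(ii) Schauder's estimates in the charts of Section 2 give
$$\|v\|_{2,1/3}\leq C\big(\|Pv\|_{0,7/3}+\sup\dd^{1/3}|v|\big)$$
with $C$ independent of $\epsilon$. The nonlocal term coming from \eqref{enth} is controlled by the supremum. If the assertion fails, then along a subsequence there are points $x_*$ at which $\dd^{1/3}|v|$ is bounded below. Put $\lambda=\dd(x_*)$. Since the limits vanish, $\lambda\to0$ and $\lambda/\mu\to\infty$.

Dilate by $1/\lambda$ about the nearest $x_i$. Along a further subsequence each of the points $x_k$ converges or escapes to infinity. Let $Z$ be the set of their limits. On $\R^3\setminus Z$ the metrics converge to the flat one. The tensors $\lambda^{1/3}v$ converge to a nonzero solution of the flat equation, bounded by $C\operatorname{dist}(\cdot,Z)^{-1/3}$. This contradicts Proposition \ref{Prop.A}(i). $\square$

\begin{Lemma}\label{Lem.5}
For small $\epsilon$ the map $(h,c)\mapsto Lh-\mathcal{S}(c)$ is an isomorphism from $\mathfrak{E}\times E$ onto $\mathfrak{F}$. Its inverse is bounded uniformly in $\epsilon$ and $q$.
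\end{Lemma}

Proof. Suppose that along a sequence $\epsilon\to0$ we have
$$\|h\|_{2,1/3}+|c|=1,\qquad \|Lh-\mathcal{S}(c)\|_{0,7/3}\to0 .$$
Pass to the limits $h^{(0)},\dots,h^{(n)}$ and $\bar c$. By Lemma \ref{Lem.4}(i) and Proposition \ref{Prop.B}, $h^{(0)}=0$.

On the $i$-th body put $V=\dv h^{(i)}$. Then
$$\sigma:=\E'h^{(i)}=\K V+S_i(\bar c_i).$$
The linearization of \eqref{Bianchi} gives $\dv\sigma=0$, and so $V\in C^{2}$ by elliptic regularity. Since $\sigma=O(|y|^{-7/3})$, integration by parts gives $(\sigma,\K X_z)=0$ for all $z$. By Lemma \ref{Lem.2}, $\bar c_i=0$ and $V=0$. Now {\bf (HL)} gives $h^{(i)}=\mathsf{t}_z$, and $z=0$ by \eqref{orth} and \eqref{S}.

Thus $c\to0$, and Lemma \ref{Lem.4}(ii) gives $\|h\|_{2,1/3}\to0$. This contradiction proves injectivity with a uniform bound.

It remains to see that the index is zero. Choose a smooth positive $\Gamma$-invariant function $\kappa(x)$ which equals the surface gravity near each horizon, and substitute $d\vartheta/\kappa(x)$ for $d\tau$, with $\vartheta\in\R/2\pi\mathbb{Z}$. This identifies static tensors with $O(2)$-invariant tensors on a closed four-manifold. Up to a compact operator, $L$ becomes the restriction of an $O(2)\times\Gamma$-equivariant elliptic operator with symmetric principal symbol. So it has index zero on invariant tensors. The conditions \eqref{orth} lower the index by $\dim E$, and the unknown $c$ raises it by the same amount. $\square$

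\begin{Proposition}\label{Prop.1}
For small $\epsilon$ and every $q\in Q$, equation \eqref{mod} has a solution $(h,c)\in\mathfrak{E}\times E$ with
\begin{equation}\label{size}
\|h\|_{2,1/3}+|c|\leq C\epsilon^3,
\end{equation}
which depends continuously on $q$.
\end{Proposition}

Proof. Let $\mathcal{F}(h,c)$ be the difference of the two sides of \eqref{mod}. By Lemma \ref{Lem.3}, $\|\mathcal{F}(0,0)\|_{\mathfrak{F}}\leq C\epsilon^3$. By Lemma \ref{Lem.5}, $D\mathcal{F}(0,0)$ has a uniformly bounded inverse.

Since $\dd\geq\epsilon^3$, a tensor satisfying \eqref{size} is $O(\epsilon^2)$ in $C^{2,\alpha}$ in each rescaled chart. In these charts the geometric terms of $\mathcal{F}$ are smooth functions of $h$, with uniform bounds.

The matter terms are continuously differentiable from $C^{2,\alpha}$ to $C^{0,\alpha}$, uniformly in $\epsilon$. Indeed, if $u_1$ and $u_2$ are close in $C^1$, then $\rho'(u_1)-\rho'(u_2)$ is bounded in $C^{0,\alpha_0}$ and small in $C^0$. Hence it is small in $C^{0,\alpha}$. The same holds for $p$. Also, the enthalpy stays negative near $|y_i|=r_\infty$.

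Therefore $D\mathcal{F}(h,c)-D\mathcal{F}(0,0)$ tends to $0$ in operator norm as $\epsilon\to0$, uniformly on the ball \eqref{size}. For a suitable $C$, the map $\mathrm{Id}-D\mathcal{F}(0,0)^{-1}\mathcal{F}$ is then a contraction of this ball.

For fixed $\epsilon$, identify the manifolds belonging to neighboring $q$ by a smooth family of $\Gamma$-equivariant diffeomorphisms. We take them to be translations on $|y_i|\leq2r_\infty$ and the identity on $|x|\geq1/2$. Then $\mathfrak{E}$ is a fixed space and $\mathcal{F}$ depends continuously on $q$. So does the fixed point. $\square$

\section{Balance of the forces}

Let $\bg$ be the metric of Proposition \ref{Prop.1}, and put $\sigma=\E(\bg)$. Let $\chi_i(x)=\chi(|x-x_i|/\epsilon)$, where $\chi$ is a fixed cutoff, equal to $1$ near $0$, whose support is so small that the supports of the $\chi_i$ are disjoint. We define the force $\mathfrak{f}_i\in\R^3$ on the $i$-th body by
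\begin{equation}\label{force}
\mathfrak{f}_i\cdot z=-\int_M\sigma(z,\nabla\chi_i)\,N\,dv_g=(\sigma,\chi_i\K_{\bg}X_z).
\end{equation}
Here $X_z=X_z(y_i)$, and the second equality is \eqref{Bianchi} tested with $\chi_iX_z$. The vector $\mathfrak{f}=(\mathfrak{f}_i)$ belongs to $E$ and is continuous in $q$.

\begin{Lemma}\label{Lem.6}
$\mathfrak{f}(q)=8\pi\epsilon^4\big(\nabla W(q)+O(\epsilon^{2/3})\big)$.
\end{Lemma}

Proof. On the support of $\nabla\chi_i$ we have $\dd\sim\epsilon$. There $\hg$ differs from the flat metric by $O(\epsilon^2)$, and $h=O(\epsilon^{8/3})$. Each derivative costs a factor $\epsilon^{-1}$. If $G'$ is the flat linearized Einstein operator, it follows that
$$\sigma=\E(\hg)+G'h+O(\epsilon^{8/3}),\qquad \sigma=O(\epsilon^{2/3}).$$
For a spatial tensor $k$, write $I_j(k)=-\int k_{jl}\,\partial_l\chi_i\,dx$. Since $\int|\nabla\chi_i|\,dx=O(\epsilon^2)$,
$$\mathfrak{f}_i=I(\E(\hg))+I(G'h)+O(\epsilon^{14/3}).$$

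Extend $h$ from a neighborhood of the support of $\nabla\chi_i$ to a $C^2$ tensor on $\R^3$. Then $G'h$ is divergence free on all of $\R^3$, so $I(G'h)=0$. For the same reason, the second derivatives in \eqref{Ejk} and the constant $3\delta_{jk}$ do not contribute to $I(\E(\hg))$.

In the other terms of \eqref{Ejk} we insert
$$\hat U=\phi-\frac{|x|^2}{2}+O(\epsilon^4),\qquad \hat\omega=-\phi-\frac{|x|^2}{4}+O(\epsilon^4),\qquad \phi=-\sum_k\frac{\mu m_k}{|x-x_k|}.$$
Up to $O(\epsilon^4)$ we obtain the sum of the three tensors
\begin{align*}
k^{1}_{jl}&=-2\partial_j\phi\,\partial_l\phi+|\nabla\phi|^2\delta_{jl},\\
k^{2}_{jl}&=2x_j\partial_l\phi+2x_l\partial_j\phi-(2x\cdot\nabla\phi+6\phi)\delta_{jl},\\
k^{3}_{jl}&=\tfrac14x_jx_l-\tfrac12|x|^2\delta_{jl},
\end{align*}
where in these formulas $x_j,x_l$ denote the coordinates of $x$.

The tensor $k^3$ is divergence free. The tensor $k^2$ is locally integrable, with distributional divergence $2(\triangle\phi)x$. Hence $I(k^3)=0$ and $I(k^2)=8\pi\mu m_i\,\epsilon q_i$.

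In $k^1$ write $\phi=\phi_i+\phi_{\rm ext}$, where $\phi_i$ is the term singular at the $i$-th body. The part quadratic in $\phi_i$ contributes $0$ by parity. The part quadratic in $\phi_{\rm ext}$ is divergence free on the support of $\chi_i$. The mixed part is integrable there, with divergence $-2(\triangle\phi_i)\nabla\phi_{\rm ext}$. Hence $I(k^1)=-8\pi\mu m_i\nabla\phi_{\rm ext}(\epsilon q_i)$.

Altogether
$$\mathfrak{f}_i=8\pi\epsilon^4m_i\Big(q_i-\sum_{k\neq i}m_k\frac{q_i-q_k}{|q_i-q_k|^3}\Big)+O(\epsilon^{14/3}),$$
which is the assertion. $\square$

\begin{Lemma}\label{Lem.7}
If $\epsilon$ is small, $q\in Q$ and $\mathfrak{f}(q)=0$, then $\xi=0$ and $c=0$.
\end{Lemma}

Proof. Put $v=\mu\xi$. By \eqref{Bianchi}, \eqref{mod} and \eqref{force}, the tensor $\mu\sigma=\K_{\bg}v+\mu\mathcal{S}(c)$ satisfies
\begin{gather}
\dv_{\bg}\big(\K_{\bg}v+\mu\mathcal{S}(c)\big)=0,\label{lin1}\\
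\big(\K_{\bg}v+\mu\mathcal{S}(c),\ \chi_i\K_{\bg}X_z\big)=0\qquad\mbox{for all } i, z.\label{lin2}
\end{gather}
By elliptic regularity $v\in C^{2,\alpha}$. Note that $\|\mu\dv_{\bg}\mathcal{S}(c)\|_{0,7/3}\leq C|c|$.

We now regard $\bg$ as given, so that \eqref{lin1}, \eqref{lin2} are linear and homogeneous in $(v,c)$. Suppose that they have nonzero $\Gamma$-invariant solutions along a sequence $\epsilon\to0$. Normalize these by $\|v\|_{2,1/3}+|c|=1$, and pass to the limits $v^{(0)},\dots,v^{(n)}$ and $\bar c$.

By Lemma \ref{Lem.4}(i), $\dv\K v^{(0)}=0$ on $S^4$, so $v^{(0)}$ is a Killing field. Being static, it is a rotation of the variable $x$. Being $\Gamma$-invariant, it vanishes by {\bf (a1)}.

Near the $i$-th body we use the variable $y=y_i$. The tensor $\mu^{4/3}(\K_{\bg}v+\mu\mathcal{S}(c))$ converges to
$$\bar\sigma=\K v^{(i)}+S_i(\bar c_i),$$
and $\dv\bar\sigma=0$. On the support of $\chi_i$, where $|y|\leq C\epsilon^{-2}$, it is bounded by $C(1+|y|)^{-4/3}$. On the same set, with derivatives taken in $y$,
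$$|\K_{\bg}X_z|\leq C\big((1+|y|)^{-2}+\epsilon^4+\epsilon^2(1+|y|)^{-4/3}\big)\leq C(1+|y|)^{-2}.$$
The three terms come from $\bg_i$, from the other summands of $\hg$, and from $h$ and the cutoff $\zeta_i$. The product of the two bounds is integrable on $\R^3$. By dominated convergence, \eqref{lin2} gives $(\bar\sigma,\K X_z)=0$ for all $z$. So $\bar c_i=0$ and $v^{(i)}=0$ by Lemma \ref{Lem.2}.

Thus $c\to0$, and Lemma \ref{Lem.4}(ii) gives $\|v\|_{2,1/3}\to0$. This contradicts the normalization. $\square$\\

Proof of Theorem \ref{Th.1}. Let $\mathcal{H}$ be the Hessian of $W|_E$ at $\bar q$, which is invertible by {\bf (a2)}. By Lemma \ref{Lem.6}, for a suitable $C$ and small $\epsilon$ the continuous map
$$q\mapsto q-\frac{1}{8\pi\epsilon^4}\mathcal{H}^{-1}\mathfrak{f}(q)$$
sends the ball $|q-\bar q|\leq C\epsilon^{2/3}$ of $E$ into itself. Brouwer's theorem gives a point $q$ of this ball with $\mathfrak{f}(q)=0$. By Lemma \ref{Lem.7} and \eqref{mod}, $\E(\bg)=0$.

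Outside the stars, \eqref{mod} with $c=0$ is a quasilinear elliptic system with smooth coefficients. So $\bg$ is smooth there, including on the manifolds $D^2\times S^2$ at the horizons. Restriction to a diameter of $D^2$ shows that $g$ and $N$ are smooth up to $\partial M$ and satisfy \eqref{BC}. Regularity at the center of $D^2$ means that the surface gravities are those of $\hg$.

We finally enlarge all lengths by $1/\mu$. This gives (i). Property (ii) is built into \eqref{enth}, and (iii) follows from \eqref{size} and the definition of $\hg$. $\square$

\section{Supplementary remark}

The symmetry assumption {\bf (a1)} serves to remove the rotations of the whole configuration. Central configurations without such a symmetry are not treated here. We also make no claim on the continuation of the solutions to large masses, on their uniqueness, or on their dynamical stability.

The conjecture that de Sitter space is the only simply connected vacuum solution with a {\it single} horizon, see \cite{BGH,Am}, is not affected, since our vacuum solutions have at least three.

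\vspace{10mm}

{\bf\large Appendix}\\

We record the facts about the two simplest limiting geometries.

\begin{Proposition}\label{Prop.A}
Let $P_0$ be a homogeneous elliptic system of second order with constant coefficients on $\R^3$.

(i) Let $Z$ be a nonempty finite set. If $P_0v=0$ on $\R^3\setminus Z$ and $|v|\leq C\operatorname{dist}(\cdot,Z)^{-1/3}$, then $v=0$.

(ii) Let $P=P_0+O(|y|^{-1})\partial^2+O(|y|^{-2})\partial+O(|y|^{-3})$ for large $|y|$, with the corresponding bounds on the derivatives of the coefficients. If $Pv=0$ for large $|y|$ and $v=O(|y|^{2/3})$, then there is a constant $v_\infty$ such that $v-v_\infty=O(|y|^{-2/3})$ and $\partial v=O(|y|^{-5/3})$.
\end{Proposition}

Proof. (i) The singularities are removable, as in Lemma \ref{Lem.4}(i). A bounded entire solution has Fourier transform supported at the origin, so it is constant. By decay it is zero.

(ii) Cut $v$ off near the origin, and suppose that $v=O(|y|^{t})$ with $0<t<1$. Schauder's estimates give $P_0v=O(|y|^{t-3})$. The fundamental matrix of $P_0$ is homogeneous of degree $-1$, so its convolution with $P_0v$ is $O(|y|^{t-1})$. The difference between $v$ and this convolution is an entire solution of sublinear growth, hence a constant.

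Taking $t=2/3$ we see that $v$ is bounded. We may then take $t=1/3$, which gives the bound for $v-v_\infty$. The bound for $\partial v$ follows from Schauder's estimates, since $P(v-v_\infty)=O(|y|^{-3})$. $\square$

\begin{Proposition}\label{Prop.B}
On the unit sphere $S^4$, with $\Lambda=3$ and $T=0$, the equation $\E'h=\K\dv h$ has only the solution $h=0$.
\end{Proposition}

Proof. Taking the divergence and integrating by parts, we see that $\dv h$ is a Killing field. A divergence is orthogonal to all Killing fields, so $\dv h=0$. Then $\E'h=0$, which is equivalent to $\Ric'h=3h$, that is,
$$\nabla^*\nabla h+8h-2(\tr h)\bg_0-\nabla^2\tr h=6h .$$
The trace of this equation is $-\triangle\tr h=3\tr h$. The eigenvalues of $-\triangle$ on $S^4$ are $0,4,10,\dots$, so $\tr h=0$. What is left is $\nabla^*\nabla h+2h=0$, and $h=0$. $\square$

\end{document}
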